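\documentclass[11pt]{amsart}
\usepackage[left=1.3in,right=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\R{\mathbb R}
\def\A{\mathcal A}

\title[A short proof of Arnold diffusion]{A short proof of the genericity of Arnold diffusion in nearly integrable Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a short proof that Arnold diffusion is cusp-residual among nearly integrable positive definite Hamiltonian systems. It works for $n\ge3$ degrees of freedom in the $C^r$-topology, $r\ge2$, and so contains Cheng's theorem for $n=3$, $r\ge6$. Neither normal forms nor invariant cylinders are used. A random potential makes the minimal heteroclinic orbits finite in number for all cohomology classes at once. Thin potential walls keep the Aubry set disconnected in a covering space along a whole resonant path, double resonances included.
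\end{abstract}
\maketitle

\section{Introduction}
The example of \cite{A64} led Arnold to a conjecture \cite{A66} about Hamiltonians of the form
\begin{equation}
H(p,q)=h(p)+\epsilon P(p,q),\qquad (p,q)\in\R^n\times\T^n .
\end{equation}
\noindent{\bf Conjecture}. {\it Let $n\ge3$, and prescribe neighborhoods of two tori $p=p'$, $p=p''$ lying in the same component of a level of $h$. For typical $P$ and small $\epsilon$, some orbit visits both.}

\smallskip
The meaning of ``typical'' adopted here is due to Mather \cite{M04}. We use the formulation of \cite{C18}.

\begin{defi}
Let $B_D=\{p\in\R^n:\|p\|\le D\}$, and let $\mathfrak S_a$ be the sphere of radius $a$ in $C^r(B_D\times\T^n,\R)$. A \emph{cusp-residual} set is a set
$$
\mathfrak C_a=\{\lambda P:\ P\in\mathfrak R_a,\ \lambda\in R_P\},
$$
where $\mathfrak R_a$ is residual in $\mathfrak S_a$ and each $R_P$ is residual in an interval $[0,a_P]$, $0<a_P\le a$.
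\end{defi}

\begin{theo}\label{main}
Let $n\ge3$ and $r\ge2$ be integers, and let $h\in C^r(B_D,\R)$ have positive definite Hessian. Let $E>\min h$ be such that the closed hypersurface $h^{-1}(E)$ lies in $B_D$. Given $\delta>0$ and $p^\star,p^*\in h^{-1}(E)$, there is a cusp-residual set $\mathfrak C_{\epsilon_0}$ such that, whenever $\epsilon P\in\mathfrak C_{\epsilon_0}$, the Hamiltonian $h+\epsilon P$ has an orbit $(p(t),q(t))$ with $\|p(t^\star)-p^\star\|<\delta$ and $\|p(t^*)-p^*\|<\delta$ for some $t^\star,t^*\in\R$.
\end{theo}

The case $n=3$, $r\ge6$ is Theorem 1.1 of Cheng \cite{C18}. Our proof relies on the basic facts of weak KAM theory listed in Section 2, and on no earlier result about diffusion. It has two new ingredients.

The first is a random potential. Almost surely, among any $n+2$ long minimizing curves, two come polynomially close to each other. Minimizers can then be shortened at little cost by erasing loops. It follows that the action potential is H\"older in the cohomology class, and that each class has only finitely many minimal heteroclinic orbits. No hyperbolicity is needed.

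The second is the choice of the resonant path. Only a dense set of perturbations has to be treated, provided the treatment is robust. We take a trigonometric polynomial, cross its resonances almost orthogonally, and add thin walls along the path. The Aubry set then avoids a wall at every point of the path, so one mechanism serves for single and double resonances alike.

Section 2 splits Theorem \ref{main} into three statements. The random potential is treated in Section 3, and the connecting orbits are built in Section 4. The path and the walls are chosen in Section 5. The averaged system is studied in Section 6, and the chain is obtained from it in Section 7. Section 8 completes the proof.

The variational approach goes back to Mather \cite{M93,M04}. The {\it a priori} unstable case was treated in this way by Cheng and Yan \cite{CY1,CY2} and by Bernard \cite{B08}, and single resonances of nearly integrable systems by Bernard, Kaloshin and Zhang \cite{BKZ}. The proof in \cite{C18} rests on \cite{CZ,C17a,C17b,LC}. Other approaches are due to Kaloshin and Zhang \cite{KZ}, for two and a half degrees of freedom, and to Marco \cite{Mar}. Cheng and Xue \cite{CX} treat $n\ge3$, $r\ge7$, and obtain orbits through any finite list of balls. All these proofs of the conjecture construct normally hyperbolic cylinders and need a separate analysis of strong multiple resonances.

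Several ideas below are borrowed. Lemma \ref{close} is a quantitative relative of the generic finiteness theorems of Ma\~n\'e \cite{Man} and of Bernard and Contreras \cite{BC}. Lemma \ref{isolation} is a variant of the isolation lemma of \cite{MVV}, and multiscale random potentials appear in ergodic optimization in \cite{BZ}. The use of H\"older dependence to handle uncountably many classes at once is due to Cheng and Yan, who derive it from the area between invariant circles. Section 4 is an autonomous version of Bernard's form of the Arnold mechanism \cite{B08}; see also \cite{LC}. Finite coverings were used for this purpose in \cite{F98,CP,B08}. The estimate of Lemma \ref{semi} comes from \cite{BKZ}.

\section{The transition chain}
We take $\T=\R/\Z$. Another period only changes the $C^r$-norm to an equivalent one, which makes no difference to the proof. We write $|\cdot|$ for the maximum norm and $C$ for various constants.

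Call $H\in C^2(\R^n\times\T^n)$ \emph{admissible} if $C^{-1}\le\partial_p^2H\le C$ and $H(0,q)<0$ for all $q$. Its Lagrangian $L$ is then bounded below by a positive constant. Put
$$
A_c(\gamma)=\int\big(L(\dot\gamma,\gamma)-c\cdot\dot\gamma\big)\,dt,\qquad c\in\R^n .
$$
We call a curve an orbit if it is the projection of one. Mather's function $\alpha=\alpha_H$ is convex and superlinear, with $\alpha(0)<0$. Moreover $|\alpha_H-\alpha_{H'}|\le\sup|H-H'|$, and $\alpha_H=H$ if $H$ depends only on $p$.

We work on the covering $\pi:M=\R^n/2\Z^n\to\T^n$. For $c\in\alpha^{-1}(0)$, let $d_c(x,y)$ be the infimum of $A_c$ over curves of any duration from $x$ to $y$ in $M$. Let $d^\infty_c(x,y)$ be the lower limit as the duration tends to infinity. A curve is \emph{semi-static} if each of its pieces realizes $d_c$. The Aubry set is $\A(c)=\{x:d_c^\infty(x,x)=0\}$.

The following facts are standard \cite{CI,Fa,CS,CP}. They hold on $\T^n$ as well as on $M$, and (F2)--(F4) do not need the condition $H(0,q)<0$.

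\smallskip
{\bf (F1)} Any two distinct points of $\R^n$ are joined by a curve minimizing $A_0$ among curves of all durations. Each such minimizer is an orbit of zero energy.

{\bf (F2)} Closed curves have $A_c\ge0$. The function $d_c$ is Lipschitz, vanishes on the diagonal and satisfies the triangle inequality. The set $\A(c)$ is compact and non-empty, and
$$
d_c^\infty(x,y)=\min_{a\in\A(c)}\big(d_c(x,a)+d_c(a,y)\big).
$$
If $x\ne y$ and $d_c(x,y)+d_c(y,x)=0$, then $x,y\in\A(c)$. This relation divides $\A(c)$ into compact connected sets, the \emph{static classes}, and $d_c(x,a)+d_c(a,y)$ depends on $a\in\A(c)$ only through its class. Each class is a union of complete semi-static curves. The limit set of a semi-static half-curve lies in a single class.

{\bf (F3)} Let $u(y)-u(x)\le d_c(x,y)$ for all $x,y$. A curve is \emph{calibrated} by $u$ if the increment of $u$ along each piece equals $A_c$. Such a curve is a semi-static orbit, $u$ is differentiable at its interior points, and its momentum is $c+du$ wherever $du$ exists. The function $u$ is a (weak KAM) \emph{solution} if every point is the end of a calibrated curve defined on $(-\infty,0]$. \emph{Forward solutions} are defined in the same way with $[0,\infty)$. For $a\in\A(c)$, $d_c(a,\cdot)$ is a solution and $-d_c(\cdot,a)$ is a forward solution. An infimum of solutions is a solution if it is finite, and every solution satisfies
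\begin{equation}\label{rep}
u=\min_{a\in\A(c)}\big(u(a)+d_c(a,\cdot)\big).
\end{equation}

{\bf (F4)} The solutions are exactly the semi-concave functions with $H(c+du,q)=0$ almost everywhere, and such a function exists only if $\alpha(c)=0$. Forward solutions are the semi-convex ones. The semi-concavity is uniform in $c$. If uniformly semi-concave functions $u_j$ converge uniformly to $u$ and $x_j\to x$, then $du_j(x_j)\to du(x)$ whenever these derivatives exist.

\smallskip
The \emph{graph} of a solution is the set of points $(c+du(x),x)$ at which $du$ exists.

\begin{defi}
An admissible Hamiltonian is \emph{tame} if
\begin{enumerate}
\item $d_c(x,y)$ is continuous on $\alpha^{-1}(0)\times M\times M$;
\item each $c\in\alpha^{-1}(0)$ has finitely many static classes in $M$;
\item for each such $c$, only finitely many complete semi-static curves, up to time shift, go from one class to a different one.
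\end{enumerate}
A \emph{chain} is a continuous path in $\alpha^{-1}(0)$ each point of which has at least two static classes in $M$.
\end{defi}

A chain of a tame Hamiltonian plays the role of the transition chain of \cite{C18}. We produce such chains only for a dense set of Hamiltonians. This suffices because the conclusion of Theorem \ref{main} is an open condition.

\begin{theo}\label{tame}
If $H$ is admissible, there are potentials $V$, arbitrarily small in $C^r(\T^n)$, such that $H-V$ is tame.
\end{theo}

\begin{theo}\label{connect}
Let $H$ be tame and let $K\subset\R^n\times M$ be closed and invariant under its flow. If $K$ contains the graph of a solution for one point of a chain, then it contains the graphs of all solutions for all points of the chain.
\end{theo}

For the third statement we normalize the data of Theorem \ref{main}. After lowering $E$ slightly, moving $p^\star,p^*$ accordingly and reducing $\delta$, we may assume that $\{h\le E\}$ lies in the interior of a ball $B_{D'}$ with $D'<D$. Cut $h$ off near $\partial B_D$ and add a large convex function which vanishes on $B_{D'}$. This extends $h|_{B_{D'}}$ to $\R^n$ with $C^{-1}\le\partial^2h\le C$. Perturbations are extended by a fixed cut-off equal to $1$ on $B_{D'}$. Finally we translate $p$ and subtract a constant, so that
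$$
E=0,\qquad h(0)=\min h<0 .
$$

\begin{theo}\label{chain}
Each $P_1$ in a dense subset of $C^r(B_D\times\T^n)$ admits $\epsilon_1>0$ with the following property. If $0<\epsilon<\epsilon_1$ and $\|P-P_1\|_{C^2(\R^n\times\T^n)}<\epsilon_1$, then $h+\epsilon P$ is admissible and has a chain whose ends lie within $\delta/2$ of $p^\star$ and $p^*$.
\end{theo}

\section{The finiteness of minimal heteroclinic orbits}
In this section we prove Theorem \ref{tame}. Fix a smooth $\phi:\R^n\to[0,1]$, equal to $1$ on $\{|q|\le1\}$ and supported in $\{|q|<2\}$. Fix a small $\sigma>0$. For $\rho=2^{-j}$, $j\ge2$, and $x\in\rho\Z^n/\Z^n$, define a \emph{bump} on $\T^n$ by
$$
\phi_{\rho,x}(q)=\sigma\rho^{r+1}\phi\Big(\frac{q-x}\rho\Big),\qquad\text{and put}\quad V=\sum_{\rho,x}\xi_{\rho,x}\phi_{\rho,x},
$$
where the $\xi_{\rho,x}$ are independent and uniform in $[0,1]$. Bumps of one scale have bounded overlap, so $\|V\|_{C^r}\le C\sigma$. We show that $H-V$ is almost surely tame.

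All objects in this section refer to $H-V$, whose Lagrangian is $L+V$. The constants $C$ are independent of the coefficients and of $c$. The set $\alpha^{-1}(0)$ lies in a fixed ball, $|d_c|\le C_1$, and orbits of zero energy have speed at most $C_0$. Here a \emph{path} means a Lipschitz curve of speed at most $C_0$. By (F1), paths suffice to compute $d_c$.

\begin{lem}\label{isolation}
Fix $c\in\R^n$, a family $\mathcal F$ of paths of bounded duration, distinct bumps $\phi_1,\dots,\phi_N$ and numbers $\eta,\tau>0$. The probability that there exist $\gamma_1,\dots,\gamma_N\in\mathcal F$ with
$$
A_c(\gamma_i)<\inf_{\mathcal F}A_c+\eta,\qquad \int\phi_i(\gamma_i)\,dt\ge\tau,\qquad \int\phi_j(\gamma_i)\,dt=0\quad(j\ne i)
$$
is at most $N^N(\eta/\tau)^{N-1}$.
\end{lem}
\begin{proof}
The event is open, hence measurable. Freeze all coefficients except those of $\phi_1,\dots,\phi_N$, which form $\xi\in[0,1]^N$. Write $m(\xi)=\inf_{\mathcal F}A_c$ and $\theta=\eta/\tau$. If $\xi$ is in the event and $\xi'_i\le\xi_i-\theta$ for some $i$, testing with $\gamma_i$ gives $m(\xi')<m(\xi)$. So the difference of two points of the event cannot have both a coordinate $\ge\theta$ and a coordinate $\le-\theta$. Hence the event meets each hyperplane $\sum\xi_i=s$ in a set of diameter at most $N\theta$. Integrate over $s\in[0,N]$.
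\end{proof}

Call a path \emph{cheap} for $c$ if all its pieces have $A_c\le C_1+1$. Semi-static curves are cheap. So is any path from $x$ to $y$ with $A_c\le d_c(x,y)+1$. Define $\kappa$ by
$$
\kappa^{-1}=n(n+2)+(n+1)(n+r+1)+1 .
$$

\begin{lem}\label{close}
Almost surely, for all large $T$ and all $c\in\alpha^{-1}(0)$, among any $n+2$ cheap paths of duration $T$ there are two whose images in $\T^n$ are at distance at most $CT^{-\kappa}$.
\end{lem}
\begin{proof}
It suffices to treat $T=\rho^{-1/\kappa}$ with $\rho=2^{-j}$. Suppose that the images of $n+2$ cheap paths $\gamma_i$ are more than $3\rho$ apart. Each $\gamma_i$ spends time at least $\rho^nT$ in a cube $\{|q-x_i|\le\rho\}$ with $x_i\in\rho\Z^n/\Z^n$. The other paths avoid the support of $\phi_{\rho,x_i}$.

Let $\mathcal F$ consist of all paths of duration $T$, so that $\inf_{\mathcal F}A_c\ge-C_1$. Replacing $c$ by a nearest point of $T^{-1}\Z^n$ changes actions in $\mathcal F$ by at most $C$. For this point the event of Lemma \ref{isolation} occurs, with $N=n+2$, $\eta=C$ and $\tau=\sigma T\rho^{n+r+1}$. Summing over the grid points and the choices of bumps, we bound the probability by
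$$
C\,T^n\rho^{-n(n+2)}\big(T\rho^{n+r+1}\big)^{-(n+1)}=C\rho .
$$
The Borel--Cantelli lemma concludes the proof.
\end{proof}

\begin{lem}\label{short}
Almost surely, the following holds for all large $T$ and all $c\in\alpha^{-1}(0)$. Let $\gamma$ be a path from $x$ to $y$ in $M$ with $A_c(\gamma)\le d_c(x,y)+\frac12$. Then there is a path $\gamma'$ from $x$ to $y$, of duration at most $T$, such that $A_c(\gamma')\le A_c(\gamma)+CT^{-\kappa}$ and $\pi\gamma'$ lies in the $CT^{-\kappa}$-neighborhood of $\pi\gamma$.
\end{lem}
\begin{proof}
Suppose that $A_c(\gamma)\le d_c(x,y)+1$ and that $\gamma$ has duration $t>T$. Cut it into $n+1$ blocks, and each block into $2n+3$ pieces, all of the same duration. Apply Lemma \ref{close} to the $n+2$ odd-numbered pieces of a block. We find in each block an arc which contains a whole piece and whose ends are $Ct^{-\kappa}$-close in $\T^n$. Closing it by a short segment gives a loop in $\T^n$, of class $m_i\in\Z^n$. Loops have non-negative action, so the arc has action at least $-Ct^{-\kappa}$.

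Some non-empty subfamily of $m_1,\dots,m_{n+1}$ has its sum in $2\Z^n$. Replace the corresponding arcs by the short segments joining their ends. The result still lifts to a path from $x$ to $y$ in $M$. Its action has grown by at most $Ct^{-\kappa}$, and its projection stays within $Ct^{-\kappa}$ of $\pi\gamma$. Its duration is at most $\vartheta t$, where $\vartheta<1$ depends only on $n$.

Repeat until the duration is at most $T$. The errors are dominated by a geometric series of sum $CT^{-\kappa}<\frac12$, so each step is legitimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tame}]
(1) Lemma \ref{short} gives $d_{c'}\le d_c+CT^{-\kappa}+CT|c-c'|$ for all large $T$. So $d_c$ is H\"older continuous in $c\in\alpha^{-1}(0)$.

(2) Deck transformations permute the static classes. Hence the projections of two classes are equal or disjoint. They are compact and contain cheap paths of any duration. By Lemma \ref{close} there are at most $n+1$ projections, and so at most $2^n(n+1)$ classes.

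(3) Fix $N$ with $(N-1)\kappa>8n$. For $T=2^j$ take $c'\in T^{-2}\Z^n$ in a fixed large ball and $a',b'\in T^{-1}\Z^n/2\Z^n$. There are at most $CT^{4n}$ such triples. Let $\mathcal F$ consist of the paths of duration at most $2T$ whose ends lie within $1/T$ of $a'$ and $b'$, and let $\eta=T^{-\kappa/2}$. The series $\sum_jT^{4n}\eta^{N-1}$ converges. By the Borel--Cantelli lemma, almost surely:

\smallskip
$(*)$ {\it For any $N$ distinct bumps and any rational $\tau>0$, if $j$ is large, the event of Lemma \ref{isolation} occurs for no triple $(c',a',b')$.}
\smallskip

Suppose that, for some $c$, infinitely many semi-static curves $\gamma_i$ go from a class $S$ to a class $S'\ne S$. We may assume that the orbits $\pi\gamma_i$ are distinct. By (2), each $\gamma_i$ has a point $z_i\notin\A(c)$.

We first arrange that each of $N$ curves has a point of its own. A velocity of zero energy is determined by its base point and oriented direction. So at most one other orbit $\pi\gamma_j$ is tangent to $\pi\gamma_i$ at $\pi z_i$, namely the one going the opposite way. Join $i$ to this $j$. Every finite subgraph has no more edges than vertices, so it has a vertex of degree at most two and, by induction, is $3$-colorable. We may therefore keep $N$ curves no two of which are joined. Each passes through $\pi z_i$ only finitely often, because its ends tend to $\pi\A(c)$. After moving $z_i$ slightly along $\gamma_i$, the point $\pi z_i$ lies outside the compact set $\pi\A(c)\cup\bigcup_{j\ne i}\pi\gamma_j$. Choose a bump $\phi_i$ which is positive at $\pi z_i$ and whose support misses this set.

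Fix $a\in S$ and $b\in S'$. Since $\gamma_i$ is semi-static, $d_c(a,z_i)+d_c(z_i,b)=d_c(a,b)$. There are paths from $a$ to $z_i$, arbitrarily close to $S\cup\gamma_i$, with action arbitrarily close to $d_c(a,z_i)$. To get one, go almost minimally from $a$ to a backward limit point of $\gamma_i$, jump to $\gamma_i$ by a short segment, and follow $\gamma_i$. The first part stays near $S$, because $d_c(a,\cdot)+d_c(\cdot,a)$ is small on it. The same holds from $z_i$ to $b$.

Shorten both paths by Lemma \ref{short} and concatenate them. For every large $T$ we obtain a path from $a$ to $b$ through $z_i$, of duration at most $2T$ and action at most $d_c(a,b)+CT^{-\kappa}$, which avoids the support of $\phi_j$ for $j\neq i$. Its speed is bounded, so the integral of $\phi_i$ along it is at least some rational $\tau>0$ independent of $T$. Let $(c',a',b')$ be a triple nearest to $(c,a,b)$. Then $|A_{c'}-A_c|\le C/T$ on $\mathcal F$, and $\inf_{\mathcal F}A_{c'}\ge d_c(a,b)-C/T$. These $N$ paths contradict $(*)$.
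\end{proof}

\section{The construction of connecting orbits}
In this section we prove Theorem \ref{connect}. Let $H$ and $K$ be as in its statement. A static class $S$ of $c$ is \emph{reached} if, for $a\in S$, the graph of $d_c(a,\cdot)$ over some neighborhood of $S$ lies in $K$.

\begin{lem}\label{source}
Let $u$ be a solution for $c$ and let $b\in\A(c)$. There is $a\in\A(c)$ such that the equality $u=u(a)+d_c(a,\cdot)$ holds at $b$ and in a neighborhood of the class of $a$.
\end{lem}
\begin{proof}
Write $a\preceq a'$ if $u(a')=u(a)+d_c(a,a')$. This is a partial order on the finite set of classes. Take a minimal $a\preceq b$. On the class of $a$, the terms of (\ref{rep}) coming from the other classes are strictly larger than $u$. This remains true nearby.
\end{proof}

Let $S\ni a$ and $S'\ni b$ be distinct classes of $c$. We say that $S$ is \emph{adjacent} to $S'$ if the set
$$
I=\{x\in M:\ d_c(a,x)+d_c(x,b)=d_c(a,b)\}
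$$
meets no third class. Any class can be joined to any other by a sequence of adjacent ones. Indeed, take a longest sequence $a=a_0,\dots,a_m=b$ of points in distinct classes with $\sum d_c(a_i,a_{i+1})=d_c(a,b)$. If a step were not adjacent, we could insert a point of a third class. That class would be new, since a repetition would give a cycle of zero total action through distinct classes.

\begin{lem}\label{gate}
Let $S$ be reached and adjacent to $S'$. Let $c_j\to c$ in $\alpha^{-1}(0)$, and let $b_j\in\A(c_j)$ tend to $b\in S'$. Then some class of $c_j$ is reached for each large $j$. Moreover, $S'$ is reached.
\end{lem}
\begin{proof}
Fix $a\in S$ and put $u=d_c(a,\cdot)$. Let $O$ be an open neighborhood of $S$ over which the graph of $u$ lies in $K$.

{\it Step 1: an isolated heteroclinic orbit.} A Hausdorff limit of almost minimizing curves from $a$ to $b$ is a connected subset of $I$. Hence $I\setminus\A(c)\ne\varnothing$. At any point $z$ of this set, join a backward curve calibrated by $u$ to a forward curve calibrated by $-d_c(\cdot,b)$. The resulting curve $\gamma$ satisfies
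$$
u(\gamma(-t))+A_c(\gamma|_{[-t,t]})+d_c(\gamma(t),b)=d_c(a,b),\qquad t\ge0 .
$$
So it lies in $I$ and is calibrated by $u$. Its backward limit set is not in $S'$, for otherwise $u(z)=u(b)+d_c(b,z)$, which forces $z\in S'$. Similarly its forward limit set is not in $S$. Thus $\gamma$ goes from $S$ to $S'$.

By tameness there are finitely many such curves. They are injective and disjoint, because $du$ determines their velocity. Choose one, with $\gamma(0)\in O\setminus\A(c)$, and a small $\tau>0$. There is a small closed ball $G\subset O\setminus\A(c)$ centered at $\gamma(0)$ such that $I\cap G\subset\gamma((-\tau,\tau))$. Lift $G$ and $\gamma$ together to $\R^n$, and define the Lipschitz function
$$
w(y)=\min_\zeta\big(u(z)+c\cdot z+A_0(\zeta)\big),\qquad y\in\R^n,
$$
where $\zeta$ runs over the curves from a point $z\in G$ to $y$. By (F1), curves realizing $w(y)$ are orbits of zero energy.

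{\it Step 2: there is $\eta>0$ such that, if $j>1/\eta$, $|y|>1/\eta$ and
\begin{equation}\label{low}
w(y)-c_j\cdot y+d_{c_j}(y,b_j)<d_c(a,b)+\eta,
\end{equation}
then every orbit realizing $w(y)$ lies in $K$.}

Otherwise there is a sequence of counterexamples $\zeta_i:[0,T_i]\to\R^n$ with $\eta\to0$. Then $T_i\to\infty$, and a subsequence converges to an orbit $\zeta$ with $\zeta(0)\in G$. The left side of (\ref{low}) is at least
$$
u(\zeta_i(0))+(c-c_j)\cdot\zeta_i(0)+A_{c_j}(\zeta_i|_{[0,t]})+d_{c_j}(\zeta_i(t),b_j).
$$
By the continuity of $d_c$ in $c$, we get
$$
u(\zeta(0))+A_c(\zeta|_{[0,t]})+d_c(\zeta(t),b)\le d_c(a,b),\qquad t\ge0 .
$$
So $\zeta(0)\in I$ and $\zeta$ is calibrated by $u$. Hence $\zeta=\gamma(s+\cdot)$ with $|s|<\tau$.

Extend $\zeta_i$ to negative times by a curve calibrated by $u$. Since $u$ is differentiable at $\gamma(s)$, the extensions also converge to $\gamma(s+\cdot)$. Thus $\zeta_i(-s)$ is interior to $G$ for large $i$. The curve $\zeta_i|_{[-s,T_i]}$ still realizes $w$: by calibration if $s\ge0$, and because increments of $u$ are at most $A_c$ if $s<0$. Attach to it a short arc in $G$ which is calibrated by $u$ and ends at $\zeta_i(-s)$. The new curve again realizes $w$, so it is a single orbit. Its initial part lies in the graph of $u$ over $O$, and its final part agrees with $\zeta_i$. Therefore $\zeta_i|_{[0,T_i]}$ lies in $K$, a contradiction.

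{\it Step 3: a solution for $c_j$.} For $y\in M$ put
\begin{align*}
u_j(y)&=\liminf_{m\in2\Z^n,\ |m|\to\infty}\big(w(y+m)-c_j\cdot(y+m)\big)\\
&=\min_{z\in G}\big(u(z)+(c-c_j)\cdot z+d^\infty_{c_j}(z,y)\big).
\end{align*}
To see the equality, note that minimizers with large displacement have long duration. Conversely, since $\inf L>0$, long curves with bounded $A_{c_j}$ have large displacement. The second expression shows that $u_j$ is a solution for $c_j$.

We claim that, for $j>1/\eta$, its graph over the open set
$$
O_j=\{u_j+d_{c_j}(\cdot,b_j)<d_c(a,b)+\eta\}
$$
lies in $K$. Let $y\in O_j$, and choose $m_i$ along which the lower limit is attained. By Step 2, the orbits realizing $w(y+m_i)$ lie in $K$ for large $i$. Parametrize them to end at time $0$. A subsequence converges in $M$ to an orbit $\zeta$ lying in $K$, with $\zeta(0)=y$. The first expression for $u_j$ gives $u_j(y)\ge u_j(\zeta(-t))+A_{c_j}(\zeta|_{[-t,0]})$. So $\zeta$ is calibrated by $u_j$, and the claim follows from (F3).

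Taking $z=\gamma(0)$ gives $\limsup u_j(b_j)\le d_c(a,b)$. Thus $b_j\in O_j$ for large $j$. Lemma \ref{source}, applied to $u_j$ and $b_j$, gives a point $a_j$. On its class, $u_j+d_{c_j}(\cdot,b_j)$ equals $u_j(b_j)$. So this class lies in $O_j$, and it is reached.

For the last assertion take $c_j=c$ and $b_j=b$. Then some $z\in G$ satisfies
$$
d_c(a,z)+d_c(z,a_j)+d_c(a_j,b)=u_j(b)\le d_c(a,b).
$$
Hence $a_j\in I\cap\A(c)=S\cup S'$. If $a_j\in S$, we may replace it by $a$ in this inequality and get $z\in S$, which is false. So $a_j\in S'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{connect}]
If $K$ contains the graph of one solution for $c$, then some class is reached, by Lemma \ref{source}. If some class is reached, all are, by Lemma \ref{gate}. In that case $K$ contains the graph of every solution. Indeed, a backward semi-static curve with a limit point $a$ is calibrated by $d_c(a,\cdot)$ and enters every neighborhood of $a$, so it lies in $K$.

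Let $R$ be the set of points of the chain with these equivalent properties. It is closed by (F4). To see that it is open, let $c_j\to c\in R$. Semi-static curves are unbounded in $\R^n$, so we can choose points $b_j,b'_j$ at distance $\frac12$ in one class of $c_j$. Along a subsequence they converge to points $b\ne b'$ with $d_c(b,b')+d_c(b',b)=0$. Thus $b\in\A(c)$. Since $c$ has at least two classes, some class is adjacent to that of $b$. By Lemma \ref{gate}, $c_j\in R$ for large $j$ in the subsequence. Hence $R$ is open, and it is the whole chain.
\end{proof}

\section{The resonant path and the walls}
Write $\omega=\partial h$ and $\Sigma=h^{-1}(0)$. A pair $(k,l)$ of integer vectors is \emph{primitive} if it is part of a basis of $\Z^n$. For $p\in\Sigma$ put
$$
\Delta(p,k,l)=\frac{\langle\partial^2h(p)k,l\rangle}{\langle\partial^2h(p)l,l\rangle}.
$$

\begin{lem}\label{path}
Let $\mathcal L$ be a finite set of pairwise non-parallel primitive vectors. There is a simple arc $\Gamma\subset\Sigma$ with ends within $\delta/4$ of $p^\star$ and $p^*$, divided into consecutive closed arcs $\Gamma_1,\dots,\Gamma_J$, and there are primitive vectors $k_1,\dots,k_J$, such that:
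\begin{enumerate}
\item in some neighborhood of $\Gamma_i$ in $\Gamma$, the zero set of $k_i\cdot\omega$ is exactly $\Gamma_i$;
\item each pair $(k_i,k_{i+1})$ is primitive;
\item for each $l\in\mathcal L$, the function $l\cdot\omega$ has at most one zero $p_l$ on $\Gamma$, and these zeros are distinct. Each $p_l$ is interior to some $\Gamma_i$, the pair $(k_i,l)$ is primitive, and $|\Delta(p_l,k_i,l)|\le\frac12$.
\end{enumerate}
\end{lem}
\begin{proof}
Identify $\Sigma$ with the unit sphere by the homeomorphism $\omega/\|\omega\|$. We may assume that $\mathcal L$ spans $\R^n$. The hyperplanes $l^\perp$ then cut the sphere into open convex cells, whose closures contain no antipodal points. A generic shortest arc with ends near $p^\star,p^*$ runs through distinct cells $O_0,\dots,O_s$. It passes from $O_{i-1}$ to $O_i$ through an open face lying in $l_i^\perp$, and the $l_i$ are distinct.

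Choose in turn rational directions $e_0,\dots,e_{s+1}$ and primitive vectors $m_i\perp e_i$ as follows. The points $e_0\in O_0$ and $e_{s+1}\in O_s$ are near $p^\star$ and $p^*$. For $1\le i\le s$, the point $e_i$ lies in the $i$-th face. The lattice $e_i^\perp\cap\Z^n$ is then a direct summand of rank $n-1\ge2$ containing $l_i$, so we can take $(m_i,l_i)$ primitive. Subtracting a multiple of $l_i$ from $m_i$ gives $|\Delta(e_i,m_i,l_i)|\le\frac12$. We also require $e_i\notin m_{i-1}^\perp$ for $1\le i\le s+1$. This is possible on a face because $e_{i-1}\in m_{i-1}^\perp\setminus l_i^\perp$. In particular, consecutive $m_i$ are not parallel.

It remains to join $e_i$ to $e_{i+1}$ through $O_i$. Pick
$$
x\in O_i\cap m_i^\perp\setminus m_{i+1}^\perp,\qquad x'\in O_i\cap m_{i+1}^\perp\setminus m_i^\perp,
$$
close to, but different from, $e_i$ and $e_{i+1}$ respectively. The plane they span meets $m_i^\perp$ in $\R x$ and $m_{i+1}^\perp$ in $\R x'$. So some hyperplane $m^\perp$ contains $x,x'$ and neither $e_i$ nor $e_{i+1}$. By transversality, the same is true for all $m$ in an open cone, after moving $x$ and $x'$ slightly.

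An integer vector $m$ forms a primitive pair with $m_i$ exactly when its image in $\Z^n/\Z m_i\cong\Z^{n-1}$ is primitive. By the classical count of primitive lattice points, such vectors have density $1/\zeta(n-1)\ge6/\pi^2>\frac12$ in large dilates of any ball. Hence the cone contains a vector $m$ forming primitive pairs with both $m_i$ and $m_{i+1}$.

Use the great arcs $[e_i,x]$, $[x,x']$, $[x',e_{i+1}]$, with the vectors $m_i$, $m$, $m_{i+1}$. The two short arcs which meet at each $e_i$ count as one arc.
\end{proof}

Trigonometric polynomials in $q$ with $C^r$ coefficients are dense in $C^r(B_D\times\T^n)$. Let $P_0$ be one. Choose $\mathcal L$ so that every harmonic of $P_0$ is a multiple of an element of $\mathcal L$, and take $\Gamma$ from Lemma \ref{path}.

The \emph{double points} of $\Gamma_i$ are the points $p_l$ on it, with their vectors $l$, and its junctions with $\Gamma_{i\pm1}$, with the vectors $l=k_{i\pm1}$. Each double point $\bar p$ has its number $\Delta=\Delta(\bar p,k_i,l)$. Fix $0<b<\frac12$ with $(1+|\Delta|)b<1$ at all double points. Let $W\ge0$ be a smooth function on $\T$ with $\{W>0\}=(-b/2,b/2)$. This is the wall. Put
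\begin{equation}\label{P1}
P_1=P_0-\mu\sum_{p_l}\sin^2\pi(l\cdot q-x_l)-\sum_{i}\chi_i(p)\,W(k_i\cdot q),\qquad\mu>0 .
\end{equation}
Here $x_l\in\T$ is a maximum point of the part of $P_0(p_l,\cdot)$ with harmonics in $\Z l$, viewed as a function of $l\cdot q$. The smooth function $\chi_i$ equals $1$ on $\Gamma_i$, and its support meets $\Gamma$ only in the neighborhood given by Lemma \ref{path}(1). The number $\mu$ and the height of $W$ are chosen last and can be arbitrarily small. So the functions $P_1$ are dense.

Let $\bar p\in\Gamma_i$ and $k=k_i$. The part of $P_1(\bar p,\cdot)$ with harmonics orthogonal to $\omega(\bar p)$ is
\begin{equation}\label{res}
\mathrm{const}-W(k\cdot q)-U(l\cdot q),
\end{equation}
where the last term is present only at double points. We have $U=W$ at a junction, while at $p_l$ the function $U\ge0$ vanishes exactly at $x_l$. In both cases $U$ is smooth, its zero set is a point or a proper arc, the pair $(k,l)$ is primitive, and
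\begin{equation}\label{thin}
|\Delta|\,\mathrm{meas}\{U>0\}<1-b .
\end{equation}

\section{Dynamics of the averaged system}
Fix $\bar p\in\Gamma_i$, and write $k=k_i$ and $B=\partial^2h(\bar p)$. In the next section we shall meet the equation
\begin{equation}\label{avg}
\Omega\cdot dw+\tfrac12\langle B\,dw,dw\rangle=W(k\cdot q)+U(l\cdot q)+e
\end{equation}
on $\T^n$, where $\Omega\in\R^n$ and $e\in\R$. We need a condition on $\Omega$ which keeps its minimal orbits out of the wall.

Let $\bar p$ be a double point. Put $\beta=\langle Bl,l\rangle$ and $\lambda_0=\int_\T\sqrt{2\beta U}$. To each $\lambda\in\R$ we associate a Lipschitz function $s$ on $\T$ with mean $\lambda$, and a number $\nu$:
\begin{align*}
s&=\frac{\lambda}{\lambda_0}\sqrt{2\beta U},&\nu&=0,&&\text{if }|\lambda|\le\lambda_0,\\
s&=\operatorname{sgn}(\lambda)\sqrt{2\beta(U+e_\lambda)},&\nu&=\Big(\int_\T\frac{dx}{s}\Big)^{-1},&&\text{if }|\lambda|>\lambda_0 .
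\end{align*}
The number $e_\lambda>0$ is determined by the mean. In the second case $s$ is the velocity of a rotating pendulum and $\nu$ is its frequency. Put $g(\lambda)=\lambda-\nu$. This function is continuous, because $\int U^{-1/2}=\infty$. It vanishes at $0$. It tends to $0$ at $\pm\infty$, because $\lambda$ and $\nu$ are two means of $s$, whose oscillation tends to $0$.

\begin{lem}\label{model}
Assume one of the following:
\begin{enumerate}
\item[(a)] the term $U$ is absent from $(\ref{avg})$, and $k\cdot\Omega=0$;
\item[(b)] it is present, and $k\cdot\Omega=\Delta\,g(\lambda)$ with $\lambda=l\cdot\Omega$.
\end{enumerate}
Let $w^-$ be semi-concave and $w^+$ semi-convex, both satisfying $(\ref{avg})$ almost everywhere. If $w^+\le w^-$ and $w^+(z)=w^-(z)$, then $W(k\cdot z)=0$.
\end{lem}
\begin{proof}
The Lagrangian of (\ref{avg}) is $\ell=\frac12\|\dot q-\Omega\|_*^2+W+U+e$, where $\|v\|_*^2=\langle B^{-1}v,v\rangle$. In case (a) put $\psi=0$, $X=\Omega$ and $F=W(k\cdot q)$. In case (b) let $\psi$ be a function on $\T$ with $\psi'=(s-\lambda)/\beta$, and put
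$$
X=\Omega+\psi'(l\cdot q)Bl,\qquad F=W(k\cdot q)+\max\{1-\lambda^2/\lambda_0^2,0\}\,U(l\cdot q).
$$
Since $\lambda\psi'+\frac\beta2\psi'^2=(s^2-\lambda^2)/2\beta$, completing the square gives a constant $e'$ such that
$$
\ell-\frac d{dt}\psi(l\cdot q)=\tfrac12\|\dot q-X\|_*^2+F+e' .
$$
By (F4), $w^-$ is a solution and $w^+$ is a forward solution. So $v=w^--\psi(l\cdot q)$ satisfies, along every curve $\zeta$,
\begin{equation}\label{dom}
v(\zeta(t_2))-v(\zeta(t_1))\le\int_{t_1}^{t_2}\Big(\tfrac12\|\dot\zeta-X\|_*^2+F+e'\Big)dt .
\end{equation}
At $z$, join a backward curve calibrated by $w^-$ to a forward curve calibrated by $w^+$. As $w^+\le w^-$ with equality at $z$, the whole curve $\gamma$ is calibrated by $w^-$. Thus (\ref{dom}) is an equality along $\gamma$. Since $v$ is bounded and $F\ge0$, we have $e'\le0$.

We claim that there is a non-empty set $Z\subset\{F=0\}$ with two properties:
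\begin{enumerate}
\item[(i)] in suitable smooth coordinates, $Z$ is the product of an interval or a rectangle with a torus, and $X|_Z$ is constant and tangent to the torus;
\item[(ii)] the closure of every complete orbit of $X$ in $\{F=0\}$ meets $Z$.
\end{enumerate}
In case (a) take $Z=\{F=0\}$. In case (b) the hypothesis gives
$$
l\cdot X=s(l\cdot q),\qquad k\cdot X=\Delta\,\big(s(l\cdot q)-\nu\big).
$$

If $|\lambda|\le\lambda_0$, take $Z=\{W(k\cdot q)=U(l\cdot q)=0\}$. Property (i) holds because $(k,l)$ is primitive and $s=\nu=0$ on $Z$. If $|\lambda|<\lambda_0$, then $Z=\{F=0\}$. If $|\lambda|=\lambda_0$, then $l\cdot q$ tends to a zero of $U$ along each orbit of $X$. This proves (ii).

If $|\lambda|>\lambda_0$, let $Z$ be the union of the complete orbits of $X$ in $\{F=0\}$. Let $\varphi$ be a function on $\T$ with $\varphi'=1-\nu/s$. We have $\varphi'<1$ everywhere, and $\varphi'\le0$ where $U=0$, since $|s|$ is smallest there. Hence $\operatorname{osc}\varphi\le\mathrm{meas}\{U>0\}$. The map
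$$
q\mapsto\theta=q-\varphi(l\cdot q)\,Bl/\beta
$$
is a diffeomorphism of $\T^n$, because $l\cdot\theta=l\cdot q-\varphi(l\cdot q)$. It carries $X$ to the constant field $\Omega-g(\lambda)Bl/\beta$, which preserves $k\cdot\theta$. Along an orbit, $l\cdot q$ runs over the whole circle. So $k\cdot q=k\cdot\theta+\Delta\,\varphi(l\cdot q)$ sweeps an arc of length $|\Delta|\operatorname{osc}\varphi$. By (\ref{thin}), this is shorter than the arc $\{W=0\}$. Therefore $Z$ is the set where $k\cdot\theta$ lies in a certain non-empty arc. The claim is proved.

By (i), any $x,y\in Z$ can be joined within $Z$, in any time $T$, by a curve with $\|\dot\zeta-X\|_*\le C/T$. Then (\ref{dom}) gives $v(y)-v(x)\le C/T+e'T$. Letting $T\to\infty$, we find that $e'=0$ and that $v$ is constant on $Z$.

Now $v\circ\gamma$ is non-decreasing, and the integral of $\frac12\|\dot\gamma-X\|_*^2+F$ over $\R$ is finite. Hence each of the two limit sets of $\gamma$ contains a complete orbit of $X$ in $\{F=0\}$. By (ii), both meet $Z$. So $v\circ\gamma$ has the same limit at both ends, the integral vanishes, and $F(z)=0$.
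\end{proof}

\section{The construction of the global chain}
\begin{lem}\label{semi}
Let $H=h+\epsilon P$, with $P$ in a bounded subset of $C^2(\R^n\times\T^n)$ and $\epsilon$ small. Every solution $u$, on $\T^n$ or on $M$, is $C\sqrt\epsilon$-semi-concave and satisfies $|du|\le C\sqrt\epsilon$. The same holds for $-u$ if $u$ is a forward solution.
\end{lem}
\begin{proof}
The Legendre transformation gives $L_{vv}=O(1)$ and $L_{vq},L_{qq}=O(\epsilon)$. Let $\gamma:[-T,0]\to M$ be calibrated and end at $x$. Comparison with the curves $\gamma(t)\pm(1+t/T)y$ gives
$$
u(x+y)+u(x-y)-2u(x)\le C\big(T^{-1}+\epsilon+\epsilon T\big)|y|^2 .
$$
Take $T=\epsilon^{-1/2}$. The bound on $du$ follows by periodicity. The other cases are identical.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chain}]
Take $P_1$ from (\ref{P1}). Let $\bar p$ be a double point of $\Gamma_i$, with the notation of Section 6. The vectors $Bk$, $Bl$, $\omega(\bar p)$ are independent, because $B$ is positive definite and $k,l\perp\omega(\bar p)$. So there is a continuous map $\xi:\Gamma_i\to\R^n$ with
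$$
Bk\cdot\xi(\bar p)=\Delta,\qquad Bl\cdot\xi(\bar p)=0,\qquad\omega(\bar p)\cdot\xi(\bar p)=0 .
$$
We take its support so close to $\bar p$ that, apart from $\bar p$, it contains no zero of $l\cdot\omega$, no double point and no end of $\Gamma_i$. For $p\in\Gamma_i$ put
$$
\tilde c(p)=p+\sqrt\epsilon\,\sum_{\bar p}g\Big(\frac{l\cdot\omega(p)}{\sqrt\epsilon}\Big)\xi(p),
$$
where the sum runs over the double points of $\Gamma_i$, each with its own $g$, $l$ and $\xi$. Since $g(0)=0$, we have $\tilde c(p)=p$ at the ends of each $\Gamma_i$. So $\tilde c$ is continuous on $\Gamma$.

Let $c(p)$ be the radial projection of $\tilde c(p)$ to the convex hypersurface $\alpha^{-1}(0)$ of $h+\epsilon P$. This is a continuous path. Since $|\alpha-h|\le C\epsilon$, its ends lie within $\delta/2$ of $p^\star,p^*$ for small $\epsilon$. We claim that, if $\epsilon_1$ is small,
\begin{equation}\label{wall}
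\A(c(p))\cap\{k_i\cdot q\in\Z\}=\varnothing\qquad\text{for all }i\text{ and all }p\in\Gamma_i .
\end{equation}
This proves the theorem. Indeed, take $m\in\Z^n$ with $k_i\cdot m=1$. If $a\in\A(c(p))$, then also $a+m\in\A(c(p))$. These two points lie in different components of $M\setminus\{k_i\cdot q\in\Z\}$, hence in different static classes.

Suppose that (\ref{wall}) fails for a fixed $i$ along sequences $\epsilon_j\to0$, $P^{(j)}\to P_1$ and $p_j\to\bar p\in\Gamma_i$. Write $k=k_i$, $B=\partial^2h(\bar p)$, $c_j=c(p_j)$ and $\Omega_j=\omega(c_j)/\sqrt{\epsilon_j}$. We pass to subsequences freely.

{\it The frequencies.} If $\bar p$ is a double point, assume that $l\cdot\omega(p_j)/\sqrt{\epsilon_j}\to\lambda\in[-\infty,\infty]$, and put $y=g(\lambda)\xi(\bar p)$, with $g(\pm\infty)=0$. Otherwise put $y=0$. In both cases $\tilde c(p_j)=p_j+\sqrt{\epsilon_j}(y+o(1))$ and $\omega(\bar p)\cdot y=0$. So $h(\tilde c(p_j))=o(\sqrt{\epsilon_j})$, while $h(c_j)=O(\epsilon_j)$. Rays from the origin are transverse to $\Sigma$, hence $c_j-\tilde c(p_j)=o(\sqrt{\epsilon_j})$. It follows that
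\begin{equation}\label{freq}
\Omega_j=\omega(p_j)/\sqrt{\epsilon_j}+By+o(1).
\end{equation}

Assume that $m\cdot\Omega_j$ converges in $[-\infty,\infty]$ for every $m\in\Z^n$. Let $\Lambda$ be the group of those $m$ for which the limit is finite, and choose $\Omega\in\R^n$ so that the limit is $m\cdot\Omega$ on $\Lambda$. The group $\Lambda$ is orthogonal to $\omega(\bar p)$, and it contains an integer vector whenever it contains a non-zero multiple of it. By (\ref{freq}), $k\in\Lambda$. If $\bar p$ is a double point and $\lambda$ is finite, then $l\in\Lambda$, $l\cdot\Omega=\lambda$ and $k\cdot\Omega=\Delta g(\lambda)$. In all other cases $k\cdot\Omega=0$, and $l\notin\Lambda$ if $l$ is defined.

{\it The limit equation.} The Aubry set in $M$ projects into the Aubry set in $\T^n$. So the latter contains a point $z_j$ with $k\cdot z_j\in\Z$, and we may assume that $z_j\to z$. Let $\bar d_j$ be the potential $d_{c_j}$ computed on $\T^n$, and put
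$$
w_j^-=\bar d_j(z_j,\cdot)/\sqrt{\epsilon_j},\qquad w_j^+=-\bar d_j(\cdot,z_j)/\sqrt{\epsilon_j}.
$$
Then $w_j^+\le w_j^-$, and both vanish at $z_j$. By Lemma \ref{semi} and (F4), we may assume that $w_j^\pm\to w^\pm$ uniformly, and that $dw_j^\pm\to dw^\pm$ boundedly almost everywhere. The limit $w^-$ is semi-concave, $w^+$ is semi-convex, and $w^+\le w^-$ with equality at $z$.

Divide the Hamilton--Jacobi equation by $\epsilon_j$ and apply Taylor's formula. For either sign we get
$$
\Omega_j\cdot dw_j+\tfrac12\langle B\,dw_j,dw_j\rangle+P_1(\bar p,q)=-h(c_j)/\epsilon_j+o(1)\quad\text{in }L^\infty .
$$
The constants on the right are bounded, and we may assume that they converge. In particular $\Omega_j\cdot dw_j$ is bounded, and so are its Fourier coefficients $2\pi\sqrt{-1}\,(m\cdot\Omega_j)\hat w_j(m)$. Hence $w$ has harmonics only in $\Lambda$, and so has $\langle B\,dw,dw\rangle$.

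Now pass to the limit in the Fourier coefficients of the equation with $m\in\Lambda$. By (\ref{res}), both $w^-$ and $w^+$ satisfy (\ref{avg}) with the same constant $e$, the term $U$ being present exactly when $\bar p$ is a double point and $l\in\Lambda$. Lemma \ref{model} gives $W(k\cdot z)=0$. But $k\cdot z\in\Z$ and $W(0)>0$. This contradiction proves (\ref{wall}).
\end{proof}

\section{Proof of Theorem \ref{main}}
Let $\mathcal D$ be the set of $F\in C^r(B_D\times\T^n)$ such that $h+F$ has an orbit which visits both open $\delta$-balls and whose energy is less than the minimum of $h+F$ on $\partial B_D\times\T^n$. Such an orbit is defined for all time. The set $\mathcal D$ is open, since the visits involve only a finite piece of orbit.

Let $P_1$ be given by Theorem \ref{chain}, let $P$ lie in a small neighborhood of $P_1$, and let $\epsilon$ be small, uniformly in $P$. By Theorem \ref{tame} there is a potential $V$, as small as we like compared with $\epsilon$, such that
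$$
H=h+\epsilon P-V=h+\epsilon(P-V/\epsilon)
$$
is tame. By Theorem \ref{chain}, $H$ has a chain with ends $c^\star,c^*$ within $\delta/2$ of $p^\star,p^*$. Let $K$ be the closure of the union of the orbits of zero energy which meet $\{\|p-p^\star\|<\delta\}$. By Lemma \ref{semi}, $K$ contains the graphs of the solutions for $c^\star$. By Theorem \ref{connect} it contains those for $c^*$, and these lie in the open set $\{\|p-p^*\|<\delta\}$. So some orbit of zero energy visits both balls. It stays in $B_{D'}\times\T^n$, where neither $h$ nor $P$ was modified. Thus $\epsilon P-V\in\mathcal D$, and therefore $\epsilon P\in\overline{\mathcal D}$.

Let $\mathcal U$ be the union of the open sets $N$ for which there is $a_N>0$ with $\epsilon N\subset\overline{\mathcal D}$ for all $\epsilon\in(0,a_N)$. We have just shown that $\mathcal U$ is dense. It is also open and invariant under positive scaling. Hence, for any $\epsilon_0>0$, it meets $\mathfrak S=\mathfrak S_{\epsilon_0}$ in an open dense set. Cover $\mathcal U\cap\mathfrak S$ by countably many of the sets $N$, with $a_N\le\epsilon_0$.

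For an open interval $Q\subset(0,a_N)$ with rational ends, consider the set
$$
\{P\in N\cap\mathfrak S:\ \epsilon P\notin\mathcal D\text{ for all }\epsilon\in Q\}.
$$
It is closed in $N\cap\mathfrak S$. Its interior is empty, for otherwise the multiples $\epsilon P$ would fill a non-empty open subset of $\overline{\mathcal D}\setminus\mathcal D$. Removing these countably many nowhere dense sets from $\mathcal U\cap\mathfrak S$ leaves a residual set $\mathfrak R_{\epsilon_0}$.

Each $P\in\mathfrak R_{\epsilon_0}$ lies in some $N$ of the cover. Put $a_P=a_N$. Then $R_P=\{\epsilon\in(0,a_P):\epsilon P\in\mathcal D\}$ is open and dense in $[0,a_P]$. The resulting cusp-residual set $\mathfrak C_{\epsilon_0}$ is contained in $\mathcal D$, which proves Theorem \ref{main}. \qed

\medskip
\noindent{\bf Remark}. The set $\mathfrak C_{\epsilon_0}$ can be chosen independently of $p^\star$ and $p^*$. Apply the theorem with $\delta/2$ to all pairs in a finite $\delta/2$-net of $h^{-1}(E)$, and intersect the sets $\mathfrak R_{\epsilon_0}$ and the sets $R_P$.

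\begin{thebibliography}{MVV}
\bibitem[A64]{A64} V. I. Arnold, {\it Instability of dynamical systems with several degrees of freedom}, Soviet Math. Dokl. {\bf 5} (1964), 581--585.
\bibitem[A66]{A66} V. I. Arnold, {\it The stability problem and ergodic properties of classical dynamical systems}, Proc. Internat. Congress Math. (Moscow, 1966), 387--392.
\bibitem[B08]{B08} P. Bernard, {\it The dynamics of pseudographs in convex Hamiltonian systems}, J. Amer. Math. Soc. {\bf 21} (2008), 615--669.
\bibitem[BC]{BC} P. Bernard and G. Contreras, {\it A generic property of families of Lagrangian systems}, Ann. of Math. {\bf 167} (2008), 1099--1108.
\bibitem[BKZ]{BKZ} P. Bernard, V. Kaloshin and K. Zhang, {\it Arnold diffusion in arbitrary degrees of freedom and normally hyperbolic invariant cylinders}, Acta Math. {\bf 217} (2016), 1--79.
\bibitem[BZ]{BZ} J. Bochi and Y. Zhang, {\it Ergodic optimization of prevalent super-continuous functions}, Int. Math. Res. Not. (2016), 5988--6017.
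\bibitem[CS]{CS} P. Cannarsa and C. Sinestrari, {\it Semiconcave functions, Hamilton--Jacobi equations, and optimal control}, Birkh\"auser, 2004.
\bibitem[C17a]{C17a} C.-Q. Cheng, {\it Uniform hyperbolicity of invariant cylinder}, J. Differential Geom. {\bf 106} (2017), 1--43.
\bibitem[C17b]{C17b} C.-Q. Cheng, {\it Dynamics around the double resonance}, Cambridge J. Math. {\bf 5} (2017), 153--228.
\bibitem[C18]{C18} C.-Q. Cheng, {\it The genericity of Arnold diffusion in nearly integrable Hamiltonian systems}, arXiv:1801.02921.
\bibitem[CX]{CX} C.-Q. Cheng and J. Xue, {\it Arnold diffusion in nearly integrable Hamiltonian systems of arbitrary degrees of freedom}, arXiv:1503.04153.
\bibitem[CY1]{CY1} C.-Q. Cheng and J. Yan, {\it Existence of diffusion orbits in a priori unstable Hamiltonian systems}, J. Differential Geom. {\bf 67} (2004), 457--517.
\bibitem[CY2]{CY2} C.-Q. Cheng and J. Yan, {\it Arnold diffusion in Hamiltonian systems: a priori unstable case}, J. Differential Geom. {\bf 82} (2009), 229--277.
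\bibitem[CZ]{CZ} C.-Q. Cheng and M. Zhou, {\it Global normally hyperbolic invariant cylinders in Lagrangian systems}, Math. Res. Lett. {\bf 23} (2016), 685--705.
\bibitem[CI]{CI} G. Contreras and R. Iturriaga, {\it Global minimizers of autonomous Lagrangians}, IMPA, 1999; revised version, CIMAT, 2000.
\bibitem[CP]{CP} G. Contreras and G. P. Paternain, {\it Connecting orbits between static classes for generic Lagrangian systems}, Topology {\bf 41} (2002), 645--666.
\bibitem[F98]{F98} A. Fathi, {\it Orbites h\'et\'eroclines et ensemble de Peierls}, C. R. Acad. Sci. Paris S\'er. I {\bf 326} (1998), 1213--1216.
\bibitem[Fa]{Fa} A. Fathi, {\it Weak KAM theorem in Lagrangian dynamics}, lecture notes, version 10, 2008.
\bibitem[KZ]{KZ} V. Kaloshin and K. Zhang, {\it Arnold diffusion for smooth systems of two and a half degrees of freedom}, Ann. of Math. Studies {\bf 208}, Princeton Univ. Press, 2020.
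\bibitem[LC]{LC} X. Li and C.-Q. Cheng, {\it Connecting orbits of autonomous Lagrangian systems}, Nonlinearity {\bf 23} (2010), 119--141.
\bibitem[Man]{Man} R. Ma\~n\'e, {\it Generic properties and problems of minimizing measures of Lagrangian systems}, Nonlinearity {\bf 9} (1996), 273--310.
\bibitem[Mar]{Mar} J.-P. Marco, {\it Arnold diffusion for cusp-generic nearly integrable convex systems on $\mathbb A^3$}, arXiv:1602.02403.
\bibitem[M93]{M93} J. N. Mather, {\it Variational construction of connecting orbits}, Ann. Inst. Fourier {\bf 43} (1993), 1349--1386.
\bibitem[M04]{M04} J. N. Mather, {\it Arnold diffusion, I: announcement of results}, J. Math. Sci. {\bf 124} (2004), 5275--5289.
\bibitem[MVV]{MVV} K. Mulmuley, U. V. Vazirani and V. V. Vazirani, {\it Matching is as easy as matrix inversion}, Combinatorica {\bf 7} (1987), 105--113.
\end{thebibliography}
\end{document}
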